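# Motion by mean curvature in the dynamical $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dynamical $\Phi^4_3$ model is the renormalized Allen–Cahn equation in three dimensions, driven by space-time white noise. Its phase boundaries have long been predicted to move by mean curvature. We prove this, for all times and through singularities, when the interface width $\varepsilon$ tends to zero and the noise amplitude is at most $\varepsilon^{1/2}|\log\varepsilon|^{-\kappa}$. The exponent $1/2$ is critical for the scaling of the equation. We construct a stationary flat interface from correlation inequalities and bend it, together with its noise, into a barrier for the maximum principle.

## 1. Introduction

We determine the sharp interface limit $\varepsilon\to0$ of the equation

$$(\partial_t-\Delta)\phi_\varepsilon=\varepsilon^{-2}(\phi_\varepsilon-\phi_\varepsilon^3)+\sigma_\varepsilon\xi,\qquad (t,x)\in\mathbb R_+\times\mathbb T^3,\tag{1.1}$$

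where $\xi$ is space-time white noise and the cube is renormalized. This is the dynamical $\Phi^4_3$ model [Hai14, MW17], the Langevin dynamics of a ferromagnet with a non-conserved order parameter. At low temperature it has two phases [CGW22], and the classical prediction [AC79, KO82] is that the boundary between them moves by mean curvature. We prove this whenever $\sigma_\varepsilon\le\varepsilon^{1/2}|\log\varepsilon|^{-\kappa}$, for a universal $\kappa$ (Theorem 2.1). In units of the interface width the noise has strength $\theta=\varepsilon^{-1/2}\sigma_\varepsilon$. Thus the exponent $1/2$ corresponds to a fixed temperature, and we miss this regime only by logarithms.

Without noise the result is due to Evans, Soner and Souganidis [ESS92]. With space-time white noise, interface limits are known in one dimension [Fun95]. In higher dimensions the noise has been taken constant in space [Fun99, Web10] or, recently, smooth in space [XZ26]. The closest result is that of Bertini, Buttà and Pisante [BBP17], who obtain Brakke flows for noise mollified at scale $\varepsilon^\alpha$, $0<\alpha\le1$. In three dimensions they need $\sigma_\varepsilon=o(\varepsilon^{(1+3\alpha)/2})$, and their hypothesis excludes white noise. For the renormalized equation, small noise large deviations are known at fixed $\varepsilon$ [HW15]. There are also results for the Cahn–Hilliard equation with white noise multiplied by a large power of $\varepsilon$ [BYZ19, BM24], and for Ising models with Kac interactions [DOPT94, KS95]. We know of no published sharp interface limit for (1.1).

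In units of the interface width, the curvature is a force of size $\varepsilon$, while the noise is almost of order one. So the noise cannot be treated as an error in a deterministic barrier. Our barrier is a random flat interface which solves the stochastic equation exactly. It has zero velocity because it is in equilibrium, and it stays flat by Gaussian domination. We bend it by an approximate isometry and transport its noise by the same map. All resulting errors then carry a factor of the curvature. The two solutions to be compared differ by a distribution, so we first apply the multiplicative transform of Jagannath and Perkowski [JP23], which turns both equations into classical PDEs.

Equilibrium interfaces on mesoscopic patches were used as barriers by Caputo, Martinelli, Simenhaus and Toninelli [CMST11], who found the lifetime of a droplet in the zero temperature Ising model up to logarithms. The passage from smooth barriers to the level set flow follows the scheme of [BS98].

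Section 2 contains the main theorem and the transformed equation. The flat interface is constructed in Section 3 and its noise is bent in Section 4. Section 5 proves the theorem, and Section 6 lists some remaining questions.

*Notation:* We write $\mathcal L=\partial_t-\Delta$, $f(u)=u-u^3$ and $q(x)=\tanh(x/\sqrt2)$, so that $q''+f(q)=0$. For $z=(t,x)$ let $|z|=|t|^{1/2}+|x|$. The parabolic Hölder–Besov space $\mathcal C^\alpha$ carries its Littlewood–Paley norm $\|\cdot\|_\alpha$. On a box we use the restriction norm, which is equivalent to the supremum of the norms on unit sub-boxes. Spatial Hölder–Besov spaces are denoted by $C^\alpha$. We freely use Schauder estimates and the continuity of the product $\mathcal C^\alpha\times\mathcal C^{\alpha'}\to\mathcal C^{\alpha\wedge\alpha'}$ for $\alpha+\alpha'>0$; see [BCD11, Hai14]. Objects on a torus are identified with periodic ones.

## 2. The transformed equation

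Put $L=\varepsilon^{-1}$ and $\Lambda=\log L$. We work with $\phi(t,x)=\phi_\varepsilon(\varepsilon^2t,\varepsilon x)$ on the torus of side $L$. We will also need larger tori and a smooth external field $h=h(x)$.

Let $K$ be a truncated heat kernel as in [Hai14, Section 5], and let $\xi_\delta$ be a mollification of $\xi$ at parabolic scale $\delta$. We take $K$ and the mollifier compactly supported and radial in $x$. With $J=K*$ we have $\mathcal LJ=\mathrm{Id}+R$, where $R$ is convolution with a test function. Set

$$Z=\theta J\xi_\delta,\quad Z_2=Z^2-a,\quad Z_3=Z^3-3aZ,\quad X=JZ_2,\quad Q=JZ_3,$$

where $a=\mathbb EZ^2$ and $b=\mathbb E[XZ_2]$. Consider

$$\mathcal L\phi=f(\phi)+(3a-9b+\mathfrak c)\phi+h+\theta\xi_\delta.\tag{2.1}$$

Here $\mathfrak c$ is any constant with $|\mathfrak c|\le\theta$, which allows for other choices of the finite part of the counterterm. For initial data in $C^{-3/5}$ the solutions converge in probability as $\delta\to0$ [Hai14, Theorem 1.15], and the limit is global in time [MW17]. For $h=0$ this limit defines the solution of (1.1).

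Given $g\in C(\mathbb T^3)$, let $w$ be the viscosity solution [CGG91, ES91] of

$$\partial_tw=|\nabla w|\operatorname{div}(\nabla w/|\nabla w|),\qquad w(0)=g.$$

Let $g_\varepsilon\in C(\mathbb T^3)$ be uniformly bounded, with $\liminf_\varepsilon\min(\pm g_\varepsilon)>0$ on every compact subset of $\{\pm g>0\}$. Examples are $g_\varepsilon=g$ and $g_\varepsilon=q(g/\varepsilon)$.

**Theorem 2.1.** *There is a universal $\kappa$ with the following property. Let $0<\sigma_\varepsilon\le\varepsilon^{1/2}|\log\varepsilon|^{-\kappa}$, and let $\phi_\varepsilon$ solve (1.1) with $\phi_\varepsilon(0)=g_\varepsilon$. Let $\chi_\varepsilon=\varepsilon^{-3}\chi(\cdot/\varepsilon)$, where $\chi\in C_c^\infty(\mathbb R^3)$ has integral one. Then, in probability,*

$$\chi_\varepsilon*\phi_\varepsilon\to\pm1\quad\text{locally uniformly on }\{(t,x):t>0,\ \pm w(t,x)>0\}.$$

*If $\{w=0\}$ is a Lebesgue null set, then $\phi_\varepsilon\to\operatorname{sgn}w$ in probability, as distributions on $(0,\infty)\times\mathbb T^3$.*

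From now on $\theta\le\Lambda^{-\kappa}$, $\zeta:=\Lambda^{4-\kappa}$, and $L$ is large. An event holds *with high probability* (w.h.p.) if its complement has probability $O(L^{-n})$ for every $n$.

### 2.1. A multiplicative transform

The transform of [JP23], written with the kernel $K$, is

$$u=e^{3X}(\phi-Z+Q)-Y,\qquad Y=JG,\qquad G=3e^{3X}(QZ_2-3bZ-3bQ).\tag{2.2}$$

Put $N_1=|\nabla X|^2-b$, $N_2=\nabla X\cdot\nabla Y-3be^{3X}Q$, $S=\theta R\xi_\delta$ and $\psi=e^{-3X}(u+Y)-Q$. By the Leibniz rule, (2.1) is equivalent to

$$\begin{aligned}\mathcal Lu={}&-6\nabla X\cdot\nabla u-6N_2+(9N_1+3RZ_2)(u+Y)-RG\\&+e^{3X}\big[(1+\mathfrak c)(Z+\psi)-3Z\psi^2-\psi^3+RZ_3-S+h\big].\end{aligned}\tag{2.3}$$

Collecting powers of $u$, we write this as

$$\mathcal Lu=f(u)+\mathcal Pu+e^{3X}h,\qquad\mathcal Pu=B\cdot\nabla u+\sum_{k=0}^3A_ku^k.\tag{2.4}$$

For any operator of this form let

$$\|\mathcal P\|=\|B\|_{-1/5}+\sum_{k\le2}\|A_k\|_{-3/5}+\|A_3\|_{L^\infty}.$$

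The coefficients of $\mathcal P=\mathcal P_\delta$ depend only on the noise within a bounded distance, and they are covariant under Euclidean motions. The following local version of the bounds in [JP23] is proved in the appendix.

**Proposition 2.2.** *As $\delta\to0$, the objects $Z,X,Q,Y,\mathcal P_\delta$ converge in probability, locally in the norms below. There is a universal $c_0>0$ such that, on any box of size polynomial in $L$ and for each $\delta\in[0,1]$, w.h.p.*

$$\|\mathcal P_\delta\|+\|(X,Q,Y)\|_{L^\infty}+\sup_t\|Z(t)\|_{C^{-3/5}}\le\zeta,\qquad\|\mathcal P_\delta-\mathcal P_0\|\le\delta^{c_0}.$$

*The probability bounds are uniform in $\delta$.*

### 2.2. Stability and the maximum principle

We need three deterministic lemmas, whose proofs are given at the end of the section.

**Lemma 2.3** (Interior estimate). *Let $u\in\mathcal C^{7/5}$ solve $\mathcal Lu=\mathcal Pu+k$ in a backward parabolic cylinder, with $\|\mathcal P\|\le1$ and $|u|,|k|\le C_0$. On a smaller backward cylinder with the same tip, $\|u\|_{7/5}\lesssim_{C_0}1$ and $\|\mathcal Pu\|_{-3/5}\lesssim_{C_0}\|\mathcal P\|$.*

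**Lemma 2.4** (Stability). *Let $\mu\in[0,1]$. Let $u,v$ be periodic, continuous on $[0,T]\times\mathbb R^3$ and locally in $\mathcal C^{7/5}$ for $t>0$, with*

$$\mathcal Lu=\mu u-u^3+\mathcal Pu,\qquad\mathcal Lv=\mu v-v^3,\qquad|v(0)|\le C_0.$$

*If $\|\mathcal P\|+\|u(0)-v(0)\|_{C^{-3/5}}\le\zeta'$, and $\zeta'$ is small depending on $C_0,T$, then $\|u(t)-v(t)\|_{L^\infty}\lesssim_{C_0,T}\zeta't^{-3/10}$.*

**Lemma 2.5** (Maximum principle). *Let $\Theta\in\mathcal C^{7/5}$ solve*

$$(\mathcal L-B\cdot\nabla-V)\Theta=k+r$$

*in a space-time box, with $\|B\|_{-1/5},\|V\|_{-3/5}\le C_0$ and $\|r\|_{-3/5}\le\zeta'$. Suppose that $k\ge1/10$ is a bounded function and that $\Theta\ge1/10$ on the parabolic boundary. If $\zeta'>0$ is small depending on $C_0$, then $\Theta\ge-C(C_0)\zeta'$. The constants do not depend on the box.*

The first two lemmas give a volume-independent form of the coming down from infinity of [MW17]. We prove it by rescaling, an approach also taken in [CG25].

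**Corollary 2.6.** *Consider (2.1) with $\delta=0$ and $|h|\le3$, on a torus of side between $L$ and $L^{20}$, started at a time $t_0$ with $|t_0|\le3L^2$. W.h.p., the function $u$ solves (2.4) on $[t_0+1,L^3]$ and satisfies there, with universal constants,*

$$\|u\|_{7/5}\lesssim1,\qquad\sup_t\|\phi(t)-u(t)\|_{C^{-3/5}}\lesssim\zeta.$$

*Proof.* Let first $\delta>0$, and suppose $\|u(t)\|_{L^\infty}\le N$. Then $N^{-1}u(t+N^{-2}\cdot,N^{-1}\cdot)$ solves the equation of Lemma 2.4 with $\mu=N^{-2}$ and an operator of norm $O(\zeta+N^{-3})$. The solution of $\dot v=-v^3$, $v(0)=1$ has $v(1)=3^{-1/2}<2/3$. Hence, if $N$ exceeds a large universal $N_0$, then $|u|\le\frac23N$ on $[t+N^{-2},t+2N^{-2}]$.

Iterating, we get $|u|\le N_0$ after a time $O(N_0^{-2})\le1/2$. Lemma 2.3 gives the first bound, and (2.2) the second. Both are uniform in $\delta$, so Proposition 2.2 and compactness allow us to pass to the limit in the bounds and in the equation. ∎

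From now on $\delta=0$ unless stated otherwise.

### 2.3. Proofs of the lemmas

*Proof of Lemma 2.3.* The product estimate gives $\|\mathcal Pu\|_{-3/5}\lesssim_{C_0}\|\mathcal P\|(1+\|u\|_{5/4})$. Insert this into the interior Schauder estimate and interpolate $\mathcal C^{5/4}$ between $L^\infty$ and $\mathcal C^{7/5}$. The resulting small multiple of $\|u\|_{7/5}$ is absorbed by the usual iteration over nested cylinders. ∎

*Proof of Lemma 2.4.* Work up to the first time at which $n(t):=\|u(t)-v(t)\|_{L^\infty}$ equals $t^{-3/10}$. For $\lambda\le1$, the function $\lambda^{3/5}u(\lambda^2\cdot,\lambda\cdot)$ is then bounded at times of order one. Its equation has coefficients $\lambda B(\lambda^2\cdot,\lambda\cdot)$ and $\lambda^{(13-3k)/5}A_k(\lambda^2\cdot,\lambda\cdot)$, which form an operator of norm $O(\lambda^{4/5}\zeta')$.

By Lemma 2.3, the times $s\simeq\lambda^2$ therefore contribute $O(\lambda^{1/5}\zeta')$ in $L^\infty$ to the Duhamel integral of $\mathcal Pu$. Summing over dyadic $\lambda$ gives

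$$n(t)\lesssim\zeta't^{-3/10}+\int_0^ts^{-3/5}n(s)\,ds.$$

Since $3/5+3/10<1$, Gronwall's lemma gives the claimed bound. In particular the stopping time is not reached. ∎

*Proof of Lemma 2.5.* Extend $\Theta,B,V,r$ to the whole space. Let $B',V'$ be mollifications of $B,V$, so fine that

$$r'=r+(B-B')\cdot\nabla\Theta+(V-V')\Theta$$

satisfies $\|r'\|_{-2/3}\lesssim\zeta'$. The norm of $(\mathcal L+\lambda)^{-1}:\mathcal C^{-2/3}\to\mathcal C^{5/4}$ tends to zero as $\lambda\to\infty$. For large $\lambda=\lambda(C_0)$, a Neumann series therefore solves

$$(\mathcal L+\lambda-B'\cdot\nabla-V')\Theta_1=r',\qquad\|\Theta_1\|_{5/4}\lesssim_{C_0}\zeta'.$$

In the box, $(\mathcal L-B'\cdot\nabla-V')(\Theta-\Theta_1)=k+\lambda\Theta_1\ge0$, and $\Theta\ge\Theta_1$ on the parabolic boundary. The coefficients are now smooth and bounded, so the weak maximum principle gives $\Theta\ge\Theta_1$. ∎

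## 3. Flat interfaces: correlation inequalities

Let $\mathcal D=\{|t|\le L^2,\ |x_1|,|x_2|\le L,\ |x_3|\le L^{1/2}\}$. Objects built from a second white noise $\tilde\xi$ carry a tilde. This section proves the following result.

**Proposition 3.1.** *If $\kappa$ is large enough, there is a coupling of a white noise $\tilde\xi$ with random functions $U,k$ such that, with probability at least $1-L^{-10}$, we have on $\mathcal D$*

$$\mathcal LU=f(U)+\tilde{\mathcal P}U+k,\qquad-2L^{-2}\le k\le1,\qquad\|U-q(x_3)\|_{7/5}\le\Lambda^{-4}.$$

### 3.1. Gibbs measures

We work on the torus of side $M=L^{20}$ and put $\beta=2/\theta^2\ge1$. Let $\mu$ be the invariant measure for $h=0$. Let $\mu^n$ be the invariant measures of the dyadic nearest neighbor discretizations, with lattice fields extended as piecewise constant functions. These are ferromagnetic $\phi^4$ measures at inverse temperature $\beta$.

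We use two known facts, valid at every coupling and mass. The measures $\mu^n$ converge weakly to $\mu$ in $C^{-3/5}$ [HS22, Theorem 2.2]. For convergent initial data, the lattice dynamics converge in probability to the continuum dynamics driven by the same noise [HM18, Theorem 1.1].

For smooth $h$ define

$$\mu_h(d\phi)\propto e^{\beta\langle\phi,h\rangle}\mu(d\phi),\qquad m_h=\int\phi\,\mu_h(d\phi).$$

**Lemma 3.2.** *The measure $\mu_h$ is well defined and invariant for the equation with field $h$. It has the following properties.*

1. *If $k,k'\ge0$, then $\operatorname{Cov}(\langle\phi,k\rangle,\langle\phi,k'\rangle)\ge0$.*
2. *If $h$ depends only on $x_3$, then so does $m_h$, and $\mu_h(e^{\langle\phi,\partial_jk\rangle})\le e^{\|k\|_{L^2}^2/(2\beta)}$ for $j=1,2$ and smooth $k$.*
3. *If moreover $h$ is symmetric about $x_3=M/4$ and nondecreasing on $(-M/4,M/4)$, then $m_h$ is nondecreasing on this interval.*

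*Proof.* For $k\ge0$, Newman's inequality [New75] says that $\langle\phi,k\rangle$ is sub-Gaussian under $\mu^n$, with its variance as parameter. Tightness and the Paley–Zygmund inequality then bound this variance uniformly in $n$. So all exponential moments are uniformly bounded, and the tilted measures $\mu^n_h$ converge to $\mu_h$ along with their Laplace transforms.

The measure $\mu_h^n$ is invariant for the lattice dynamics with field $h$. Adding $h$ is a Cameron–Martin shift of the noise, which preserves convergence in probability. Hence invariance passes to the limit. It remains to prove the three properties on the lattice. The first is the FKG inequality [GJ87].

The bound in (2) is Gaussian domination [FSS76]. We recall the proof, since $h$ is not constant. All $N$ lattice layers orthogonal to $e_j$ have the same weight $W^2$. Up to normalization, the bound says that

$$\int\prod_{i\in\mathbb Z/N}e^{-|\phi_{i+1}-\phi_i-k_i|^2/2}\,W(\phi_i)^2\,d\phi_i$$

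is maximal at $k=0$. This integral equals $\operatorname{Tr}\prod_i(\mathsf A^*\mathsf S_i\mathsf A)$. Here $\mathsf S_i$ is the unitary translation by $k_i$, and $\mathsf A=\mathsf G^{1/2}W$, with $\mathsf G$ the Gaussian convolution. Hölder's inequality for Schatten norms bounds it by $\operatorname{Tr}(\mathsf A^*\mathsf A)^N$, as required.

For (3), let $\pi$ be the reflection in a plane $x_3=x_*\in(-M/4,M/4)$ midway between two layers. On the half torus $x_*<x_3<x_*+M/2$ we have $h\ge h\circ\pi$. Conditionally on $\phi+\phi\circ\pi$, the field $\phi-\phi\circ\pi$ on this half is a ferromagnet with even single-site weights and a nonnegative external field. Its mean is nonnegative by the first Griffiths inequality [GJ87]. ∎

Fix a smooth odd function $h_0(x_3)$ as in (3), with $h_0=0$ on $[-L,L]$, $h_0=1$ on $[2L,M/4]$ and $|h_0'|\le2/L$. For $0\le s\le L^{-2}$ let $h_s=h_0-s$, and abbreviate $m_s=m_{h_s}$. The next lemma identifies the profile of the interface. It is proved in Section 3.3.

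**Lemma 3.3.** *Let $\tau\ge L^{-1/4}$ be small. Let $m\in C^2([-4L,4L])$ be nondecreasing, with $|m|\lesssim1$, $m(0)\le0$ and $|m''+f(m)+h_s|\lesssim\tau$. Then there is $x_*\in[0,\frac72L]$ such that*

$$|m(x)-q(x-x_*)|+|h_s(x)|\lesssim\tau^{c_1}\qquad\text{for }|x-x_*|\le2L^{1/2},$$

*where $c_1>0$ depends only on the bound for $|m|$.*

### 3.2. Proof of Proposition 3.1

*Step 1: the mean is bounded.* We use the tilting argument of [HS22]. Let $\chi$ be any translate of a fixed bump function with values in $[0,1]$, and let $h=h_s$. By Corollary 2.6, invariance and Jensen's inequality,

$$\tfrac12\le\mu_{h\pm\chi}\big(\pm\langle\phi,\chi\rangle\le C\big)\le\frac{e^{\beta C}}{\mu_h(e^{\pm\beta\langle\phi,\chi\rangle})}\le e^{\beta(C\mp\langle m_s,\chi\rangle)}.$$

Thus the local averages of $m_s$ are bounded. By monotonicity, $|m_s|\lesssim1$ on $|x_3|\le M/5$.

*Step 2: the choice of $s$.* As in [LM72], a generic external field suppresses fluctuations of spatial averages. Let $\chi_L(x_3)\in[0,1]$ be smooth, equal to one on $[-6L,6L]$ and supported in $[-7L,7L]$. We have

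$$-\partial_s\langle m_s,\chi_L\rangle=\beta\operatorname{Cov}_{\mu_{h_s}}(\langle\phi,\chi_L\rangle,\langle\phi,1\rangle),\qquad|\langle m_s,\chi_L\rangle|\lesssim M^2L.$$

So there is $s\in[0,L^{-2}]$ for which this covariance is $O(M^2L^3)$. Fix this $s$. Lemma 3.2(1) gives, for all $k\ge0$ supported in $|x_3|\le6L$,

$$\operatorname{Var}\langle\phi,k\rangle\lesssim\|k\|_{L^\infty}^2M^2L^3.\tag{3.1}$$

*Step 3: concentration.* Let $\Phi$ solve the equation with field $h_s$ and noise $\tilde\xi$, started from $\mu_{h_s}$ at time $-3L^2$. Let $U$ be its transform. Put $r=\zeta^{1/2}$. Let $\varphi_x$ be a spatial mollifier at scale $r$, centered at $x$, which is a product of even nonnegative functions of the coordinates. Let $\bar\varphi_x$ be its average over translations in $y=(x_1,x_2)$.

By Corollary 2.6, w.h.p.

$$|U(t,x)-\langle\Phi(t),\varphi_x\rangle|\lesssim r+\zeta r^{-3/5}\lesssim r.$$

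Next write $\varphi_x-\bar\varphi_x=\operatorname{div}_yk$, with $k=\nabla_y\Delta_y^{-1}(\varphi_x-\bar\varphi_x)$. Since $y$ is two-dimensional, Parseval's identity gives

$$\|k\|_{L^2}^2\lesssim r^{-1}\log(M/r)\lesssim r^{-1}\Lambda.\tag{3.2}$$

By Lemma 3.2(2), the probability that $|\langle\Phi(t),\varphi_x-\bar\varphi_x\rangle|>r$ is at most $4\exp(-cr^3/(\theta^2\Lambda))\le e^{-\Lambda^2}$.

Finally, $\|\bar\varphi_x\|_{L^\infty}\lesssim r^{-1}M^{-2}$. By (3.1) and Chebyshev's inequality, for $|x_3|\le5L$ the probability that $|\langle\Phi(t)-m_s,\bar\varphi_x\rangle|>r$ is at most $L^{-30}$.

Take a union bound over a space-time grid of mesh $1/L$, which has $O(L^9)$ points in the region below, and use the Hölder bound for $U$. With probability at least $1-L^{-20}$,

$$|U(t,x)-\langle m_s,\varphi_x\rangle|\lesssim r\qquad\text{for }|t|\le2L^2,\ \max_i|x_i|\le5L.\tag{3.3}$$

*Step 4: the profile.* Let $\tau=r^{1/3}$. Convolve (2.4) with an even nonnegative mollifier at parabolic scale $\tau$, and let $m(x_3)$ be the same convolution of $\langle m_s,\varphi_x\rangle$. By (3.3), the left hand side becomes $-m''+O(r\tau^{-2})$. Since $\|U\|_{7/5}\lesssim1$, we have $|U-m|\lesssim\tau$, and the right hand side becomes $f(m)+h_s+O(\tau+\zeta\tau^{-3/5})$. Hence the deterministic nondecreasing function $m$ satisfies

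$$|m''+f(m)+h_s|\lesssim\tau\qquad\text{on }[-4L,4L].$$

Also $m(0)\le0$, because $m_0$ is odd and $m_s\le m_0$ by Lemma 3.2(1).

Now apply Lemma 3.3. Since $x_*\ge0$, we have $h_s\ge-L^{-2}$ for $|x_3-x_*|\le2L^{1/2}$. Translate $x_*$ to zero and put $k=e^{3\tilde X}h_s$. Near $\mathcal D$, the difference $U-q$ is $O(\tau^{c_1})$ in $L^\infty$, and

$$\mathcal L(U-q)=f(U)-f(q)+\tilde{\mathcal P}U+k$$

is $O(\tau^{c_1})$ in $\mathcal C^{-3/5}$. The interior Schauder estimate gives $\|U-q\|_{7/5}\lesssim\zeta^{c_1/6}$, which is $o(\Lambda^{-4})$ for large $\kappa$. ∎

### 3.3. Proof of Lemma 3.3

Every interval of length $1/\tau$ contains a unit interval on which $m$ varies by $O(\tau)$. There $m''$ is constant up to $O(\tau)$, which forces $|m'|+|f(m)+h_s|\lesssim\tau$. We call such points *resting*.

A resting point in $[2L,3L]$ has $m>1$, and one in $[-3L,-2L]$ has $m<-1$. So there are $x_-<x_+$ in $[-3L,3L]$ with $m(x_\pm)=\pm1/2$. As $h_s$ is nondecreasing, $h_s(x_+)\ge0$ or $h_s(x_-)\le0$. At one of these two points, say $x_0$, we therefore have $|f(m)+h_s|\ge3/8$. Since $m'$ is bounded, $|m''|\ge1/4$ on an interval of fixed length around $x_0$, and $m$ increases there by a fixed amount.

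Choose resting points on the two sides of $x_0$, at distance between $3L^{1/2}$ and $4L^{1/2}$. Let $p_1<p_2$ be the values of $m$ at these points, so $p_2-p_1\gtrsim1$. Put $V(p)=p^4/4-p^2/2-h_s(x_0)p$. Within distance $5L^{1/2}$ of $x_0$ we have $m''=V'(m)+O(\tau)$. Because $m$ is monotone and bounded, the energy $\frac12m'^2-V(m)$ varies there by $O(\tau)$. Hence $V'(p_i)=O(\tau)$ and $V(p_1)-V(p_2)=O(\tau)$.

The cubic polynomial

$$V(p)-V(p_1)-\tfrac14(p-p_1)^2(p-p_2)^2$$

is thus $O(\tau)$, together with its derivative, at two separated points. So all its coefficients are $O(\tau)$. This gives $p_1=-1+O(\tau)$, $p_2=1+O(\tau)$ and $h_s(x_0)=O(\tau)$.

Let $x_*$ be a zero of $m$. The energy gives $m'(x_*)=2^{-1/2}+O(\tau)$, so $m(0)\le0$ implies $x_*\ge0$. By Gronwall's lemma, $|m(x)-q(x-x_*)|\lesssim\tau e^{C|x-x_*|}$. Use this for $|x-x_*|\le(2C)^{-1}\log(1/\tau)$, and use monotonicity from there up to the two resting points. We obtain $|m-q(\cdot-x_*)|\lesssim\tau^{c_1}$ between them. In particular $|x_*-x_0|\lesssim1$, and the claim follows. ∎

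## 4. Bending the noise

Put $\eta=\Lambda^3/L$. Let $\mathcal B$ be a box of size polynomial in $L$, and let $\mathcal B'$ be its enlargement by a large universal constant. Let $F(t,x)=(t,F_t(x))$ be smooth and injective on $\mathcal B'$, with

$$|DF_t^\top DF_t-I|\lesssim\eta,\qquad|\partial_t^j\partial_x^kF_t|\lesssim_{j,k}\eta\quad\text{for }2j+|k|\ge2.\tag{4.1}$$

Given a white noise $\xi$ on $\mathcal B'$, define a white noise on $F(\mathcal B')$ by

$$\tilde\xi(\varphi)=\xi(\jmath\,\varphi\circ F),\qquad\jmath=|\det DF_t|^{1/2}.\tag{4.2}$$

Let $F^*\tilde{\mathcal P}$ be the operator with coefficients $(DF_t)^{-1}\tilde B\circ F$ and $\tilde A_k\circ F$, so that $(F^*\tilde{\mathcal P})(U\circ F)=(\tilde{\mathcal P}U)\circ F$.

**Proposition 4.1.** *If $\kappa$ is large enough, then w.h.p. $\|F^*\tilde{\mathcal P}-\mathcal P\|\le\eta\Lambda^{-4}$ on $\mathcal B$.*

We can afford to lose powers of $\Lambda$. For this reason the proof needs no cancellation of logarithmic divergences.

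*Proof.* It suffices to treat one unit box. By Euclidean covariance we may compose $F$ with a rigid motion. By locality we may then cut off $F-\mathrm{id}$. So assume that $F$ is a global diffeomorphism and that $F-\mathrm{id}$ is $O(\eta)$ with all its derivatives. By Proposition 2.2, at the cost of an error $O(L^{-2})$ we may take $\delta=L^{-2/c_0}$ in both operators. Write $|z|_\delta=|z|+\delta$, and write $\hat T=\tilde T\circ F$ for any object $T$.

*Step 1: kernels.* Let $K_\delta$ be the mollification of $K$. The Gaussian fields $Z,\hat Z$ are the integrals against $\theta\xi(dz')$ of

$$k(z,z')=K_\delta(z-z'),\qquad\hat k(z,z')=K_\delta(Fz-Fz')\jmath(z').$$

Similarly $(J\tilde T)\circ F=\hat J\hat T$, where $\hat J$ has kernel $\hat K(z,z')=K(Fz-Fz')\jmath(z')^2$. The vector $Fz-Fz'-(z-z')$ is purely spatial and is $O(\eta|z-z'|)$ at bounded distances. The mean value theorem gives

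$$|\hat k-k|\lesssim\eta|z-z'|_\delta^{-3},\qquad|\partial^n(\hat K-K)|\lesssim_n\eta|z-z'|^{-3-|n|},\tag{4.3}$$

for derivatives in $(z,z')$ of parabolic degree $|n|$. The same bounds hold for the kernels of $S$ and $R$.

Decompose $\hat K-K$ dyadically. By (4.3), the piece at scale $\lambda$ maps the unit ball of $\mathcal C^\alpha$ to functions whose derivatives of degree $|n|$ are $O(\eta\lambda^{\alpha+2-|n|})$. Hence $\hat J-J$ and $\hat R-R$ have norm $O(\eta)$ from $\mathcal C^\alpha$ to $\mathcal C^{\alpha+2}$, uniformly for $\alpha\in[-3/2,-1/2]$.

*Step 2: stochastic estimates.* Let $T$ be one of $Z,S,Z_2,Z_3,QZ_2$, and let $\alpha$ be $-\frac12,-\frac12,-1,-\frac32,-1$ respectively. For a Schwartz function $\varphi^\lambda$ rescaled to scale $\lambda\le1$ and normalized in $L^1$, we claim that

$$\|\langle T,\varphi^\lambda\rangle\|_{L^2(\mathbb P)}+\eta^{-1}\|\langle\hat T-T,\varphi^\lambda\rangle\|_{L^2(\mathbb P)}\lesssim\theta\Lambda(\lambda+\delta)^\alpha.\tag{4.4}$$

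For $|s|\le1$, build $T_s$ using Wick powers and the kernels $k+s(\hat k-k)/\eta$ and $K+s(\hat K-K)/\eta$, and similarly for $S$. Then $T_s$ is a polynomial in $s$ of degree at most six. Also $T_0=T$, and $T_\eta=\hat T$ because $\mathbb E\hat Z^2=a$. It therefore suffices to bound $T_s$ uniformly in $s$.

By (4.3), the covariance of $Z_s$ is $O(\theta^2|z-z'|_\delta^{-1})$ and has bounded range. This settles the first four cases. Wick's formula splits the product $QZ_2$ into three multiple Wiener integrals, with $j=0,1,2$ contractions. We bound the second moment of each by the squared norm of its unsymmetrized kernel. This is at most a constant times the integral of $|\varphi^\lambda(z)\varphi^\lambda(z')|$ against

$$\theta^{10}|z-z'|_\delta^{j-2}\,\big(I_j*|\cdot|_\delta^{j-3}*I_j\big)(z-z'),\qquad I_j(z)=|z|^{-3}|z|_\delta^{-j},$$

where all kernels are truncated at a bounded distance. The parabolic dimension is five. So the convolution is $O(1)$ for $j=0$, $O(\Lambda)$ for $j=1$, and $O(\Lambda^2|z-z'|_\delta^{-1})$ for $j=2$. This proves (4.4).

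Let $\nu=1/\Lambda$. Then $\delta^{-\nu}$ is a constant, so $(\lambda+\delta)^\alpha\lesssim\lambda^{\alpha+3\nu}$. Apply (4.4) to Littlewood–Paley blocks after a smooth cutoff. Hypercontractivity with $p=5/\nu$ and the embedding $B^{\alpha+2\nu}_{p,p}\subset\mathcal C^{\alpha+\nu}$ bound the $L^p(\mathbb P)$ norm of the left hand side below by $O(\theta\Lambda^4)$. By Markov's inequality, w.h.p.

$$\|T\|_{\alpha+\nu}+\eta^{-1}\|\hat T-T\|_{\alpha+\nu}\le\theta\Lambda^5.\tag{4.5}$$

*Step 3: products.* With these regularities, every remaining product in (2.3) is classical. Indeed, $X\in\mathcal C^{1+\nu}$ and $Q\in\mathcal C^{1/2+\nu}$. It follows that

$$ZQ,\ ZQ^2\in\mathcal C^{-1/2+\nu},\qquad G\in\mathcal C^{-1+\nu},\qquad Y\in\mathcal C^{1+\nu},\qquad\nabla X,\nabla Y\in L^\infty.$$

Also $|b|\lesssim\theta^4\Lambda$. Each product estimate, and each embedding into $L^\infty$, costs at most a factor $O(\sum_j2^{-j\nu})=O(\Lambda)$.

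The coefficients of $F^*\tilde{\mathcal P}_\delta$ are given by the same formulas in the hatted objects, with $J,R,\nabla$ replaced by $\hat J,\hat R,(DF_t)^{-\top}\nabla$. Step 1 and (4.5) therefore give $\|F^*\tilde{\mathcal P}_\delta-\mathcal P_\delta\|\lesssim\eta\theta\Lambda^C$ with $C$ universal. Take $\kappa\ge C+5$. ∎

## 5. Curved interfaces

Now $u$ is the transform of the solution in Theorem 2.1. We work on the events of Proposition 2.2 and Corollary 2.6.

### 5.1. A random barrier

Let $(\Sigma_t)_{t_1\le t\le t_2}$ be a smooth mean curvature flow of closed embedded surfaces in $\mathbb T^3$, continued slightly past $t_2$. Its signed distance $\mathsf d$ satisfies $|\mathcal L\mathsf d|\le C|\mathsf d|$ near the flow. For small $r_0>0$ set

$$d_0=|\mathsf d|-r_0e^{-(2C+1)(t-t_1)},\qquad d(t,x)=Ld_0(t/L^2,x/L).$$

Then there is $\gamma>0$ such that, on $\{|d|\le\gamma L\}$,

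$$|\nabla d|=1,\qquad\mathcal Ld\ge\gamma/L,\qquad|\partial_t^j\partial_x^kd|\lesssim L^{1-2j-|k|}.\tag{5.1}$$

Let $T_1=L^2t_1+T_0$, where $T_0$ is a large constant, and let $T_2=L^2t_2$.

**Proposition 5.1.** *Let $\rho>0$ be small, depending on $d_0$. Outside an event of probability $o(1)$, the bound*

$$u\le q(d-1)+\rho/2\quad\text{for }T_1\le t\le T_1+5\tag{5.2}$$

*implies $u<q(d)+\rho$ for $T_1\le t\le T_2$.*

*Proof.* Suppose that (5.2) holds and the conclusion fails. Consider the first time of failure, and a space-time grid of mesh $1/L$ containing the time $T_1+5$. By the Hölder bound for $u$, there is a grid point $z_0=(t_0,x_0)$ with $t_0\ge T_1+5$ such that

$$u\le q(d)+\rho\ \text{ on }[T_1,t_0],\qquad u(z_0)\ge q(d(z_0))+\rho-o(1).\tag{5.3}$$

There are $O(L^9)$ grid points. It suffices to exclude (5.3) for each of them outside an event of probability $2L^{-10}$.

Put $H=\Lambda^3$. If $\pm d(z_0)\ge H/2$, then $u(t_0-1)\le\pm1+\rho+o(1)$ on the ball of radius $H/4$ around $x_0$. We have $f(\pm1+p)\le-p$ for small $p\ge0$. So the deterministic solution started from $u(t_0-1)$ is at most $\pm1+\rho/e+o(1)$ at $z_0$. By Lemma 2.4 the same holds for $u$, which contradicts (5.3). From now on, $|d(z_0)|<H/2$.

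*Step 1: the map $F$.* Choose coordinates $x=(y,x_3)$ with $z_0=0$ and $\nabla d(0)=e_3$. Put

$$\ell=L^{1/2}\Lambda,\qquad T=\ell^2\wedge(t_0-T_1)\ge5,\qquad\mathcal B=[-T,0]\times[-\ell,\ell]^2\times[-H,H].$$

With $s=100\rho$, define

$$D=d+s\frac{|y|^2-t}{\ell^2},\qquad\mathsf A=\nabla_y^2D(0),\qquad F_t(x)=(y-x_3\mathsf Ay,\ D(t,x)).$$

We have $|\mathsf A|\lesssim1/L$, and $\nabla^2d(0)e_3=0$ because $|\nabla d|=1$. Taylor's formula and (5.1) give, on $\mathcal B'$,

$$D=d(0)+x_3+O(\Lambda^2),\qquad DF_t=I+\begin{pmatrix}0&-\mathsf Ay\\(\mathsf Ay)^\top&0\end{pmatrix}+O(\eta).$$

The displayed matrix is antisymmetric, and its square is $O(\ell^2/L^2)=O(\eta)$. Thus $F$ is injective and satisfies (4.1), and $F(\mathcal B')\subset\mathcal D$.

The box $\mathcal B'$ embeds in the torus, so (4.2) defines a white noise $\tilde\xi$ on $F(\mathcal B')$. Extend it by an independent white noise, and sample $(U,k)$ from its conditional law given $\tilde\xi$ in Proposition 3.1. Outside an event of probability $2L^{-10}$, the conclusions of Propositions 3.1 and 4.1 hold. The rest of the proof is deterministic.

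*Step 2: a supersolution without noise.* Write $\mathcal N_0(v)=\mathcal Lv-f(v)$. Since $|\nabla_yd|\lesssim\ell/L$ on $\mathcal B$, we have $\mathcal LD\ge(\gamma-o(1))/L$ and $\big||\nabla D|^2-1\big|\lesssim s/L$. Also $|q''|\le\sqrt2q'$. For small $\rho$, therefore,

$$\mathcal N_0(q(D))=q'(D)\mathcal LD+q''(D)(1-|\nabla D|^2)\ge\frac{\gamma}{2L}q'(D).\tag{5.4}$$

We add a boundary layer of Fife–McLeod type [FM77]. Let

$$E=e^{-(t+T)}+\frac{\cosh y_1+\cosh y_2}{\cosh\ell}+\frac{\cosh x_3}{\cosh H},\qquad p=3q^2-2=1-3\sqrt2\,q'.$$

Then $\mathcal LE=-E$, $E\le4$ in $\mathcal B$, and $E\ge1$ on the parabolic boundary. Moreover $-p''-f'(q)p-p=1$. Set

$$v=2\rho E\,p(D)+\frac{\gamma}{10L},\qquad\omega=\rho E+\frac{\gamma}{10L}\le5\rho.$$

Each derivative of $v$ and of $\omega$ is $O(\omega)$, and $|v|\le4\omega$.

We have $\nabla_yD=o(1)$ and $|p'(D)\partial_3E|\lesssim e^{-|D|+|x_3|-H}\le e^{-H/3}$. Consequently,

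$$\big(\mathcal L-f'(q(D))\big)\big(Ep(D)\big)=(1+o(1))E+O(e^{-H/3}).$$

Combine this with (5.4), the identity $-f'(q)=2-3\sqrt2q'$ and the inequality $3\sqrt2/10<1/2$. For small $\rho$ we obtain

$$\mathcal N_0(q(D)+v)\ge(2-o(1))\omega-Cv^2\ge\omega.\tag{5.5}$$

*Step 3: restoring the noise.* Let $\mathcal N=\mathcal N_0-\mathcal P$, so that $\mathcal N(u)=0$. Our barrier is

$$\bar u=U\circ F+v.$$

Write $\Psi=U-q(x_3)$, so that $U\circ F=q(D)+\Psi\circ F$. By the chain rule,

$$\mathcal L(\Psi\circ F)-(\mathcal L\Psi)\circ F=\mathcal LF_t\cdot(\nabla\Psi)\circ F+(I-DF_tDF_t^\top):(\nabla^2\Psi)\circ F.$$

By (4.1) and Proposition 3.1, this is $O(\eta\Lambda^{-4})=o(1/L)$ in $\mathcal C^{-3/5}$. By Proposition 4.1, so is $(F^*\tilde{\mathcal P}-\mathcal P)(U\circ F)$. The equation for $U$ then gives

$$\mathcal N(U\circ F)=\mathcal N_0(q(D))+k\circ F+o(1/L)\quad\text{in }\mathcal C^{-3/5}.\tag{5.6}$$

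Next compare $\mathcal N(\bar u)-\mathcal N(U\circ F)$ with $\mathcal N_0(q(D)+v)-\mathcal N_0(q(D))$. Every term in their difference contains a factor $v$ or $\nabla v$, and also one of the small factors $\Psi\circ F$, $B$, $A_k$. After division by $\omega$, the difference is therefore $o(1)$ in $\mathcal C^{-3/5}$. Since $\omega\gtrsim1/L$ and $k\ge-2L^{-2}$, we conclude from (5.5) and (5.6) that

$$\omega^{-1}\mathcal N(\bar u)=k_1+r,\qquad k_1\ge\tfrac12,\qquad\|r\|_{-3/5}=o(1),$$

where $k_1$ is a bounded function.

Factoring differences of powers gives $\mathcal N(\bar u)-\mathcal N(u)=(\mathcal L-B\cdot\nabla-V)(\bar u-u)$, with $\|V\|_{-3/5}\lesssim1$. Hence $\Theta=(\bar u-u)/\omega$ solves an equation as in Lemma 2.5, with right hand side $k_1+r$. Its drift is $B+2\nabla\omega/\omega$ and its potential is $V+(B\cdot\nabla\omega-\mathcal L\omega)/\omega$. Both are bounded in the required norms, uniformly in $L$.

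*Step 4: comparison.* We claim that $u\le q(D-s)+\rho+o(1)$ on the parabolic boundary.

- Where $|y_i|=\ell$ or $t=-\ell^2$, we have $D-s\ge d$, and the claim follows from (5.3).
- If $T<\ell^2$, the claim on the bottom face follows from (5.2) and $D\ge d$.
- Where $|x_3|=H$, it follows from (5.3), $D\ge d$ and $|D|\ge H/3$.

On the same boundary $1\le E\le4$, so $\bar u\ge q(D)+2\rho-34\rho q'(D)-o(1)$. For small $s$ we have $q(D)-q(D-s)\ge\frac s2q'(D)=50\rho q'(D)$. Therefore $\bar u-u\ge\rho/2$, and $\Theta\ge1/10$, on the parabolic boundary.

Lemma 2.5 gives $u\le\bar u+o(1)$ in $\mathcal B$. Since $D(0)=d(0)$, $p\le1$ and $E(0)\le e^{-5}+o(1)$, we get

$$u(0)\le q(d(0))+2e^{-5}\rho+o(1).$$

This contradicts (5.3). ∎

### 5.2. Proof of Theorem 2.1

Let $u_\varepsilon(t,x)=u(L^2t,Lx)$. By Corollary 2.6 and (2.2), $u_\varepsilon$ is bounded and $\phi-u$ is uniformly $o(1)$ in $C^{-3/5}$. It thus suffices to prove that $u_\varepsilon\to\pm1$ on $\{t>0,\pm w>0\}$, locally uniformly and in probability. By symmetry we treat the minus sign.

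For $\delta>0$, (2.2) shows that $u(0)-g_\varepsilon(\varepsilon\,\cdot)$ is $O(\zeta)$ in $C^{-3/5}$. Letting $\delta\to0$, we may therefore use Lemma 2.4 from time zero as well as from later times. Comparison with the ODE $\dot v=f(v)$ shows that $|u_\varepsilon|\le1+o(1)$, locally uniformly for $t>0$.

Define a deterministic set $\Omega\subset[0,\infty)\times\mathbb T^3$ as follows. Its slice at time zero is $\{g<0\}$. A point with $t>0$ belongs to $\Omega$ if $u_\varepsilon\to-1$ in probability, uniformly on some neighborhood of it.

Let $(\Sigma_t)$ be a flow as in Section 5.1 with $\{t_1\}\times\Sigma_{t_1}\subset\Omega$. Choose $r_0$ so small that $\{t_1\}\times\{d_0(t_1,\cdot)\le r_0\}\subset\Omega$. With probability tending to one, the data at time $L^2t_1$ are bounded, and are below a negative constant on $\{d\le r_0L\}$. Here the data are $u(L^2t_1)$ if $t_1>0$, and $g_\varepsilon(\varepsilon\,\cdot)$ if $t_1=0$.

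Given $\rho$, choose $T_0$ large. On $[T_1,T_1+5]$, the deterministic solution with these data is then at most $1+\rho/4$ everywhere, and at most $-1+\rho/4$ on $\{d\le r_0L/2\}$. Lemma 2.4 gives (5.2). Since $\rho$ is arbitrary, Proposition 5.1 shows that

$$\{d_0<0,\ t_1<t<t_2\}\subset\Omega.$$

Applied to small spheres with $t_1=0$, this shows that $\Omega$ is relatively open in $[0,\infty)\times\mathbb T^3$. Applied to a slight continuation of a general flow, it shows that every smooth closed mean curvature flow that starts in $\Omega$ remains in $\Omega$.

A closed set avoided by smooth flows in this sense is a weak set flow, and a weak set flow is contained in the level set flow of its initial set; see [Ilm93] and [HeW23, Sections 7–8]. The complement of $\Omega$ has initial set $\{g\ge0\}$, whose level set flow is $\{w\ge0\}$. Hence $\{w<0\}\subset\Omega$. ∎

## 6. Possible extensions

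We close with three questions that are not settled here.

- **Fixed temperature:** For small fixed $\theta$ one expects mean curvature flow with a corrected mobility. The noise is then large on a positive fraction of the unit boxes, so (5.6) can hold only on average. We have not tried to optimize $\kappa$.
- **External fields:** A field of order $1/L$ in (2.1) should add a forcing term to the limiting flow. The flat interface would be unchanged, while the corrector $v$ would need an extra term.
- **Fluctuations:** The logarithm in (3.2) is the one predicted by a free field description of the interface. Our barriers do not resolve the interface on the scale of these fluctuations.

## Appendix A. The coefficients of the transformed equation

*Proof of Proposition 2.2.* Say that a family $(T_z)$ of smooth functions has *order* $\alpha$ if $|\langle T_z,\varphi_z^\lambda\rangle|\lesssim\lambda^{\alpha-}$ for test functions centered at $z$ at scale $\lambda\le1$. Here $\alpha-$ denotes an exponent below $\alpha$ by a fixed, sufficiently small amount. Write $X_z=X-X(z)$ and $Q_z=Q-Q(z)$.

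The construction of the renormalized model [Hai14, Theorems 10.7 and 10.22] shows that

$$Z,\quad Z_2,\quad Z_3,\quad Q_zZ,\quad T^1_z=X_zZ_2-b,\quad T^2_z=Q_zZ_2-3bZ$$

have orders $-\frac12,-1,-\frac32,0,0,-\frac12$. Their local norms have moments bounded uniformly in $\delta$, and they converge at a rate $\delta^{c_0}$. The same holds for $S$, and for $Z$ as a continuous function of time with values in $C^{-3/5}$. By locality, these bounds do not depend on the torus.

All these objects are Gaussian polynomials of degree at most five and contain a factor $\theta$. By hypercontractivity and a union bound, w.h.p. their norms are $O(\theta\Lambda^3)$ on every unit box considered, and their distances to the limits are $O(\theta\Lambda^3\delta^{c_0})$. It remains to show that $X,Q,Y$ and the coefficients in (2.3) are locally Lipschitz functions of these data. Schauder estimates give $X\in\mathcal C^{1-}$ and $Q\in\mathcal C^{1/2-}$.

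We use the reconstruction theorem [Hai14, Theorem 3.10], in the following form; see also [CZ20]. Suppose that $T_z-T_{z'}=\sum_ic_i(z,z')T_z^{(i)}$, where $T^{(i)}$ has order $\alpha_i\le0$ and $|c_i|\lesssim|z-z'|^{(1/2-\alpha_i)-}$. Then, with $\bar T(z)=T_z(z)$, the family $\bar T-T_z$ has order $1/2$. Below we write $[F]=F(z)-F(z')$.

First, $QZ=Q_zZ+Q(z)Z\in\mathcal C^{-1/2-}$. The family $T_z=Q(z)^2Z+2Q(z)Q_zZ$ satisfies $T_z-T_{z'}=[Q]^2Z+2[Q]Q_zZ$. Hence $Q^2Z\in\mathcal C^{-1/2-}$. The identity

$$2N_1=2T_z^1+2X_zRZ_2-\mathcal L(X_z^2)$$

shows that $N_1\in\mathcal C^{0-}$.

Next put $\mathsf e=e^{3X}$, $\mathsf a=3\mathsf eQ$ and

$$G_z=\mathsf a(z)Z_2+3\mathsf e(z)T_z^2+3\mathsf a(z)T_z^1.$$

Then $G_z(z)=G(z)$, and

$$G_z-G_{z'}=\big([\mathsf a]-3\mathsf e(z')[Q]-3\mathsf a(z')[X]\big)Z_2+3[\mathsf e]T_z^2+3[\mathsf a]T_z^1.$$

The first coefficient is $O(|z-z'|^{3/2-})$, so reconstruction applies. Thus $G-\mathsf a(z)Z_2$ has order $-1/2$. In particular $G\in\mathcal C^{-1-}$ and $Y\in\mathcal C^{1-}$.

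Finally let $\mathsf n=\nabla Y-\mathsf a\nabla X$. Decomposing $K=\sum_\lambda K^\lambda$ over dyadic scales, we have $\mathsf n=\sum_\lambda\mathsf n_\lambda$, where

$$\mathsf n_\lambda(z)=\langle G-\mathsf a(z)Z_2,\nabla K^\lambda(z-\cdot)\rangle.$$

Then $|\mathsf n_\lambda|\lesssim\lambda^{1/2-}$, and for $|z-z'|\le\lambda$,

$$|[\mathsf n_\lambda]|\lesssim|z-z'|\lambda^{-1/2-}+|z-z'|^{1/2-}\lambda^{0-}.$$

Summing gives $\mathsf n\in\mathcal C^{1/2-}$. Therefore $N_2=\mathsf aN_1+\mathsf n\cdot\nabla X\in\mathcal C^{0-}$.

All other products in (2.3) are classical. Each step above is a bounded multilinear operation or a composition with the exponential, so the same estimates apply to differences. The coefficients of $\mathcal P$ vanish when the data and $\mathfrak c$ do. As $\theta\Lambda^3=o(\zeta)$, the proposition follows. ∎
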